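\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\cov}{\operatorname{covol}}

\begin{document}
\title[Restriction of toral eigenfunctions in arbitrary directions]{Restriction of toral eigenfunctions to totally geodesic submanifolds in arbitrary directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $L^2$ restriction bounds for Laplace eigenfunctions on $\T^d$ that are uniform over all totally geodesic submanifolds of a given codimension $m$, rational or not. For $m\ge5$ we obtain the optimal bound $\la^{\frac m2-1}$, and for $m=4$ the bound $\la^{1+\eps}$. This settles the totally geodesic case of a conjecture of Huang and Zhang for $m\ge4$ in every dimension. For hyperplanes we obtain the upper bound conjectured by Bourgain and Rudnick up to a power of $\log\la$, again in every dimension. For $m=2,3$ we lower the known exponents to $\frac14$ and $\frac{13}{19}$.
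\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed Riemannian manifold of dimension $d\ge2$, and let $\Sigma$ be a submanifold of dimension $k$ and codimension $m=d-k$. For solutions of $-\Delta e_\la=\la^2e_\la$, Burq, G\'erard and Tzvetkov \cite{BGT} and Hu \cite{Hu} bounded the ratio $\|e_\la\|_{L^2(\Sigma)}/\|e_\la\|_{L^2(M)}$ by a constant times
\[\la^{\frac14}\quad(m=1),\qquad (\la\log\la)^{\frac12}\quad(m=2),\qquad \la^{\frac{m-1}2}\quad(m\ge3).\]
The round sphere attains these powers of $\la$. On the torus $\T^d=\R^d/(2\pi\Z)^d$ the frequencies of $e_\la$ belong to the sparse set $\E=\Z^d\cap\la S^{d-1}$, and much more is expected.

\begin{conjecture}[Bourgain--Rudnick \cite{BR1}, upper bound]\label{cBR}
If $\Sigma\subset\T^d$ is a real analytic hypersurface, then $\|e_\la\|_{L^2(\Sigma)}\le C_\Sigma\|e_\la\|_{L^2(\T^d)}$.
\end{conjecture}
\begin{conjecture}[Huang--Zhang \cite{HZ}]\label{cHZ}
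If $\Sigma\subset\T^d$ is a smooth submanifold of codimension $m\ge2$, then $\|e_\la\|_{L^2(\Sigma)}\le C_{\Sigma,\eps}\la^{\frac m2-1+\eps}\|e_\la\|_{L^2(\T^d)}$ for all $\eps>0$.
\end{conjecture}

Conjecture \ref{cBR} was proved in \cite{BR1} for $d=2,3$ when the curvature does not vanish, and by Demeter \cite{Dem} for the paraboloid in $\T^4$. Huang and Zhang \cite{HZ} proved both conjectures for totally geodesic $\Sigma$ with a fixed rational direction. For arbitrary directions they obtained the exponents $\frac1{12}$ and $\frac13$ for planes and geodesics in $\T^3$. Zhang and Zhu \cite[Theorem 1.3]{ZZ} recently proved Conjecture \ref{cHZ} for $m\ge\frac{d+3}2$, $d\ge5$, and gave bounds for totally geodesic submanifolds of every codimension.

Here we improve those bounds for every $m$. The table lists the exponents $\kappa$ in
\[\|e_\la\|_{L^2(\Sigma)}\ls\la^{\kappa+\eps}\|e_\la\|_{L^2(\T^d)}\]
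for totally geodesic $\Sigma$ with arbitrary direction and $d\ge3$.
\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{c|l|c|c}
$m$&Zhang--Zhu \cite{ZZ}&this paper&conjectured\\ \hline
$1$&$\frac1{12}$ $(d=3)$,\quad $\frac18$ $(d\ge4)$&$0$&$0$\\
$2$&$\frac13$ $(d=3)$,\quad $\frac38$ $(d\ge4)$&$\frac14$&$0$\\
$3$&$\frac34$ $(d=4)$,\quad $\frac45$ $(d=5)$,\quad $\frac{13}{16}$ $(d\ge6)$&$\frac{13}{19}$&$\frac12$\\
$\ge4$&$\frac m2-1$ if $d\le2m-3$, otherwise at least $\frac m2-\frac34$&$\frac m2-1$&$\frac m2-1$
\end{tabular}
\end{center}

The statements involve a lattice point count. For $1\le k\le d-1$ let
\[A_{k,d,\la}=\max_\Pi\#\{x\in\E:\operatorname{dist}(x,\Pi)\le1\},\]
where $\Pi$ runs over the affine planes of dimension $m=d-k$ in $\R^d$. Up to constants, this is the quantity defined in \cite{HZ} by intersecting $k$ transverse unit bands. For totally geodesic $\Sigma$ of dimension $k$ one has
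\begin{equation}\label{red}
\|e_\la\|_{L^2(\Sigma)}\ls\sqrt{A_{k,d,\la}}\,\|e_\la\|_{L^2(\T^d)}.
\end{equation}
This was proved with a logarithmic loss in \cite[Theorem 3]{HZ} and without it in \cite[Section 2]{ZZ}. We recall the short proof in Section \ref{s2}.

From now on a totally geodesic submanifold means the image in $\T^d$ of a unit ball in an affine $k$-plane. Any compact piece of a plane is covered by finitely many of these. Implied constants may depend on $d$ and $\eps$, but not on $\la$ or on the plane. We assume that $\la^2\in\Z$ and $\la\ge100$, and we write $\LL(\la)=\log\la/\log\log\la$.

\subsection{Codimension one case}
\begin{theorem}\label{t1}
Let $d\ge2$. Then
\begin{equation}\label{A1}
A_{d-1,d,\la}\ls\LL(\la)^{d-1}.
\end{equation}
Consequently every totally geodesic hypersurface $\Sigma\subset\T^d$ satisfies
\[\|e_\la\|_{L^2(\Sigma)}\ls\Big(\frac{\log\la}{\log\log\la}\Big)^{\frac{d-1}2}\|e_\la\|_{L^2(\T^d)}.\]
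\end{theorem}
For $d\ge3$ the earlier bounds were powers of $\la$. For $d=2$, \eqref{A1} says that an arc of length $\la^{1/2}$ on $\la S^1$ has $O(\LL(\la))$ lattice points. This slightly sharpens the bound $O(\log\la)$ of \cite[Lemma 2.1]{BR2}, which is the one used in \cite{HZ}.

The proof belongs to the determinant method of Bombieri and Pila \cite{BP}, and it extends the results of Jarn\'ik \cite{Jar} and Cilleruelo--C\'ordoba \cite{CC} on short arcs. On a sphere, the square of the long coordinate of a tube can be eliminated from any polynomial. So the length of the tube enters each column of an interpolation determinant at most once, whatever the degree. We gain further by using binomial polynomials, a device that also appears in Coppersmith \cite{Cop}.

\subsection{Higher codimensional cases}
Our main result removes the rationality assumption from \cite[Theorem 6]{HZ} for all $m\ge4$, and the $\eps$ as well for $m\ge5$.
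\begin{theorem}\label{t2}
Let $m=d-k\ge4$. Then
\begin{align}
A_{k,d,\la}&\ls\la^{2+\eps}\quad\text{for all }\eps>0,\quad\text{if }m=4,\label{A4}\\
A_{k,d,\la}&\ls\la^{m-2}\quad\text{if }m\ge5.\label{A5}
\end{align}
Consequently every totally geodesic $\Sigma\subset\T^d$ of codimension $m\ge5$ satisfies
\[\|e_\la\|_{L^2(\Sigma)}\ls\la^{\frac m2-1}\|e_\la\|_{L^2(\T^d)},\]
and for $m=4$ the same holds with $\la^{1+\eps}$. Conversely, for $m\ge4$, every such $\Sigma$ and every $\la$, there is an eigenfunction $e_\la\ne0$ with
\begin{equation}\label{low}
\|e_\la\|_{L^2(\Sigma)}\gs\la^{\frac m2-1}\|e_\la\|_{L^2(\T^d)}.
\end{equation}
\end{theorem}
Some loss is necessary in \eqref{A4}, since by Jacobi's formula the number of representations of $n$ as a sum of four squares is not $O(n)$. The theorem also covers some curved submanifolds of arbitrarily large dimension.
\begin{corollary}\label{cor}
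Conjecture \ref{cHZ} holds for the image in $\T^d$ of any compact smooth submanifold of an affine plane of codimension at least $4$.
\end{corollary}

The range $m\ge\frac{d+3}2$ in \cite{ZZ} comes from a pointwise error term $\la^{\frac{d-1}2+\eps}$ for the exponential sum over $\E$. We instead put the neighborhood of $\Pi$ into the weight of a theta sum. We control this sum by the geometry of numbers and by an average over $SL_2(\R)$, following Buterus, G\"otze, Hille and Margulis \cite{BGHM}; the averaging technique is due to Eskin, Margulis and Mozes \cite{EMM}. The point in our setting is that $SL_2(\R)$ may be made to act trivially in the $k$ thin directions, so that only $m$ enters the exponents. The $\eps$ is removed with a multiplicative inequality like that of Bentkus and G\"otze \cite{BG}.

The two methods also give new bounds in the remaining codimensions.
\begin{theorem}\label{t3}
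For all $\eps>0$,
\begin{align}
A_{d-2,d,\la}&\ls\la^{\frac12}\LL(\la)^{d-1}\qquad(d\ge3),\label{A2}\\
A_{d-3,d,\la}&\ls\la^{\frac{26}{19}+\eps}\qquad(d\ge4).\label{A3}
\end{align}
Consequently, for totally geodesic $\Sigma$, the ratio $\|e_\la\|_{L^2(\Sigma)}/\|e_\la\|_{L^2(\T^d)}$ is $O(\la^{\frac14+\eps})$ if $m=2$ and $O(\la^{\frac{13}{19}+\eps})$ if $m=3$.
\end{theorem}
Together with Theorem \ref{t1}, this improves both estimates on $\T^3$ in \cite[Theorem 4]{HZ}.

\begin{remark}{\rm
We do not reach the conjectured exponents for $m=2,3$, we do not remove the logarithms for $m=1$, and we do not treat general curved submanifolds. The conjectured bound for $m=2$ would imply that every $\la^{1/2}$-cap of $\la S^2$ has $O(\la^\eps)$ lattice points. A uniform bound for $m=1$ would imply that every $\la^{1/2}$-arc of $\la S^1$ has $O(1)$ lattice points. As far as we know, both statements are open.}
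\end{remark}

\section{Proof of the codimension one case}\label{s2}
Throughout, $V\subset\R^d$ is a linear subspace of dimension $m$, $P$ is the orthogonal projection onto $V$, and $P^\perp=I-P$.

\medskip\noindent\textbf{Proof of \eqref{red}.} Let $\Sigma=\{x_0+u:u\in V^\perp,\ |u|\le1\}$ and $e_\la(x)=\sum_{n\in\E}c_ne^{in\cdot x}$. Fix a nonnegative Schwartz function $\psi$ on $V^\perp$ such that $\psi\ge1$ on the unit ball and $\widehat\psi$ is supported in the unit ball. Then
\[\int_\Sigma|e_\la|^2\le\int_{V^\perp}|e_\la(x_0+u)|^2\psi(u)\,du\le\sum_{n,n'\in\E}|c_n||c_{n'}|\,|\widehat\psi(P^\perp(n'-n))|.\]
For each $n$, at most $A_{k,d,\la}$ values of $n'$ contribute, and vice versa. Now use $2|c_n||c_{n'}|\le|c_n|^2+|c_{n'}|^2$.\qed

\subsection{Lattice points of a quadric in a tube}
The next lemma is stated for general lattices because Section \ref{s4} needs them.
\begin{lemma}\label{tube}
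Let $d\ge2$, $C_0\ge1$ and $L\ge100$. Let $\Gamma\subset\R^d$ be a subgroup whose nonzero vectors have length at least $\frac12$, and let $\omega$ be a unit vector. Let $f$ be a real polynomial of degree two whose quadratic part $f_2$ satisfies $f_2(\omega)=1$ and $|f_2(x)|\le C_0|x|^2$. Then the set
\[S=\{x\in\Gamma:\ f(x)=0,\ |x\cdot\omega|\le L,\ |x-(x\cdot\omega)\omega|\le C_0\}\]
has $O(\LL(L)^{d-1})$ elements. The constant depends only on $d$ and $C_0$.
\end{lemma}
\begin{proof}
Adjoining an orthonormal basis of the orthogonal complement of $\Gamma$, we may assume that $\Gamma$ has rank $d$. By Mahler's transference theorem \cite[Chapter VIII]{Cas}, the first minimum of a lattice times the last minimum of its dual is at most $d!$. So there are independent linear forms $\xi_1,\dots,\xi_d$ of norm $O(1)$ that take integer values on $\Gamma$.

Let $N=\#S\ge1$. Let $\mathcal F_j\subset\R^S$ consist of the restrictions to $S$ of the polynomials of degree at most $j$, with $\mathcal F_{-1}=0$. Put $H_j=\mathcal F_j/\mathcal F_{j-1}$ and $n_j=\dim H_j$. Since $\mathcal F_j=\R^S$ for large $j$, we have $\sum_jn_j=N$. We shall compare two bases of $\R^S$.

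Take orthonormal coordinates $(y,z_1,\dots,z_{d-1})$ with $y=x\cdot\omega$. Let $\mathcal M_j$ be the set of monomials of degree $j$ in which $y$ has exponent $0$ or $1$. As $f$ vanishes on $S$, every homogeneous multiple of $f_2$ of degree $j$ is zero in $H_j$. We may therefore replace $y^2$ by $y^2-f_2$, which has bounded coefficients and no $y^2$ term. By induction on $j$, each monomial $\xi^\nu$ with $|\nu|=j$ is congruent modulo $f_2$ to a combination of elements of $\mathcal M_j$ whose coefficients have absolute sum at most $C^j$. The $\xi^\nu$ span $H_j$, so $\mathcal M_j$ does too, and
\begin{equation}\label{nj}
n_0=1,\qquad n_j\le2(j+1)^{d-2}.
\end{equation}
Among the subsets of $\mathcal M_j$ that form a basis of $H_j$, choose one, $\mathcal B_j$, of maximal volume. By Cramer's rule, every element of $\mathcal M_j$ has coordinates of size at most $1$ in this basis. Hence $\xi^\nu$ has coordinates of size at most $C^j$.

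The polynomials $\prod_i\binom{\xi_i}{\nu_i}$ with $|\nu|=j$ are integer valued on $S$ and equal $\xi^\nu/\nu!$ in $H_j$. Choose $n_j$ of them forming a basis $\mathcal B_j'$ of $H_j$. Since $1/\nu!\le d^j/j!$, Hadamard's inequality and \eqref{nj} show that the matrix expressing $\mathcal B_j'$ in terms of $\mathcal B_j$ has determinant of size at most $(C_1^j/j!)^{n_j}$.

Both $\mathcal B=\bigcup_j\mathcal B_j$ and $\mathcal B'=\bigcup_j\mathcal B_j'$ are bases of $\R^S$, and the change of basis is block triangular. Write $\det\mathcal B$ and $\det\mathcal B'$ for the determinants of their values on $S$. The second is a nonzero integer, and the elements of $\mathcal B_j$ are bounded by $LC_0^j$ on $S$. Thus
\[1\le|\det\mathcal B'|\le|\det\mathcal B|\prod_j\Big(\frac{C_1^j}{j!}\Big)^{n_j}\le N^{N/2}L^N\prod_j\Big(\frac{C_2^j}{j!}\Big)^{n_j}\]
with $C_2=C_0C_1$. Equivalently,
\begin{equation}\label{det}
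\frac1N\sum_jn_j\log\frac{j!}{C_2^j}\le\log L+\frac12\log N.
\end{equation}
Let $J=\lfloor(N/4)^{1/(d-1)}\rfloor$, which we may assume is large. By \eqref{nj}, $\sum_{j<J}n_j\le2J^{d-1}\le N/2$. The logarithm on the left of \eqref{det} is always at least $-C_2$, and it is at least $\frac12J\log J$ for $j\ge J$. Therefore
\[\tfrac14J\log J-C_2\le\log L+O(\log J).\]
This gives $J\ls\LL(L)$, and so $N\ls\LL(L)^{d-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}
Suppose that $x_0\in\E$ is within distance $1$ of a line with direction $\omega$. Apply Lemma \ref{tube} with $\Gamma=\Z^d$, $f(x)=|x_0+x|^2-\la^2$, $L=2\la$ and $C_0=2$. The set $x_0+S$ contains all points of $\E$ within distance $1$ of the line. This proves \eqref{A1}, and the restriction bound follows from \eqref{red}.\qed

\section{Proof of higher codimensional cases}\label{s3}
The lemmas of this section hold for every $m\ge1$. Put $\beta=2/m$ and $\mathrm e(t)=e^{2\pi it}$. Comparing with volume, we have for all $b\in\R^d$ and $r>0$
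\begin{equation}\label{box}
\#\{x\in\Z^d:|P(x-b)|\le r,\ |P^\perp(x-b)|\le4\}\ls(1+r)^m.
\end{equation}

Let $\Lambda$ be a lattice in $\R^{2d}$. For a subgroup $L\subset\Lambda$, let $\cov L$ be its covolume in its span, with $\cov\{0\}=1$. Call $L$ primitive if it is the intersection of $\Lambda$ with a subspace, and set
\[\alpha(\Lambda)=\max_{L\text{ primitive}}(\cov L)^{-1}.\]
We use two standard facts. First, for fixed $c>0$,
\begin{equation}\label{gn}
\sum_{v\in\Lambda}e^{-c|v|^2}\approx\#\{v\in\Lambda:|v|\le1\}\approx\alpha(\Lambda).
\end{equation}
Indeed, by Minkowski's second theorem each term is comparable to $\prod_i\max(1,\mu_i^{-1})$, where the $\mu_i$ are the successive minima; see \cite{Cas,BGHM}. Second, if $L,L'$ are primitive and $L\vee L'$ is the smallest primitive subgroup containing both, then by \cite[Lemma 5.6]{EMM}
\begin{equation}\label{sub}
\cov(L\cap L')\cov(L\vee L')\le\cov(L)\cov(L').
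\end{equation}

For $s\ge1$ and $t\in\R$, define a linear map of $\R^d\times\R^d$ by
\[D_{s,t}(h,g)=\big(s^{-1}Ph+P^\perp h,\ sP(g-th)+P^\perp g\big).\]
These maps satisfy
\begin{equation}\label{law}
D_{s',t'}D_{s,t}=D_{ss',\,t+t'/s^2}.
\end{equation}
Our basic quantity is
\[G(s,t)=s^{-m}\alpha(D_{s,t}\Z^{2d}).\]

\subsection{Reduction to an average over lattices}
\begin{lemma}\label{theta}
For every $a\in V^\perp$,
\[\#\{x\in\E:|P^\perp x-a|\le1\}\ls\la^m\int_0^2G(\la,t)^{\frac12}\,dt.\]
\end{lemma}
\begin{proof}
Let $q_s(x)=s^{-2}|Px|^2+|P^\perp x|^2$, whose dual form is $q_{1/s}$, and let
\[\theta(t)=\sum_{x\in\Z^d}e^{-\pi q_\la(x-a)}\mathrm e(t|x|^2).\]
The points to be counted have $q_\la(x-a)\le2$. So their number is at most
\[e^{2\pi}\int_0^1\theta(t)\mathrm e(-\la^2t)\,dt\ls\int_0^1|\theta(t)|\,dt.\]
Expand $|\theta(t)|^2$ as a sum over pairs $(y+h,y)$. By the parallelogram law and Poisson summation in $y$,
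\begin{align*}
|\theta(t)|^2&\le\sum_{h\in\Z^d}e^{-\frac\pi2q_\la(h)}\Big|\sum_{y\in\Z^d}e^{-2\pi q_\la(y+\frac h2-a)}\mathrm e(2th\cdot y)\Big|\\
&\le\la^m\sum_{h,g\in\Z^d}e^{-\frac\pi2(q_\la(h)+q_{1/\la}(g-2th))}.
\end{align*}
For $0\le t\le1$ we have $|P^\perp g|^2\le2|P^\perp(g-2th)|^2+8|P^\perp h|^2$. Hence
\[q_\la(h)+q_{1/\la}(g-2th)\ge\tfrac19|D_{\la,2t}(h,g)|^2.\]
Now \eqref{gn} gives $|\theta(t)|^2\ls\la^{2m}G(\la,2t)$.
\end{proof}

\subsection{The averaging estimate}
The next two lemmas adapt the scheme of \cite[Section 5]{EMM} and \cite{BGHM} to the maps $D_{s,t}$.
\begin{lemma}\label{contr}
For $R\ge1$, $0\le i\le2d$ and $0\ne w\in\bigwedge^i\R^{2d}$,
\[\int_0^1|D_{R,t}w|^{-\beta}\,dt\ls|w|^{-\beta},\]
with a constant independent of $R$.
\end{lemma}
\begin{proof}
The map $D_{R,t}$ is the image of $\gamma=\left(\begin{smallmatrix}R^{-1}&0\\-Rt&R\end{smallmatrix}\right)$ under a representation of $SL_2(\R)$ consisting of $m$ standard and $2k$ trivial summands. All weights of its exterior powers lie in $[-m,m]$. So these powers are direct sums of representations $\operatorname{Sym}^j\R^2$ with $0\le j\le m$. Changing $V$ only conjugates the representation by an orthogonal map, so the constants below do not depend on $V$.

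Some component $w'\in\operatorname{Sym}^j\R^2$ of $w$ has $|w'|\gs|w|$, and $|D_{R,t}w|\gs|\gamma w'|$. The case $j=0$ is trivial. Otherwise factor the binary form $w'$ as $v_1\cdots v_j$ with $v_l\in\mathbb C^2$. By compactness, the norm of a product of $j$ vectors is comparable to the product of their norms. Since $j\le m$, H\"older's inequality gives
\[\int_0^1|\gamma w'|^{-2/m}\,dt\ls\prod_{l=1}^j\Big(\int_0^1|\gamma v_l|^{-2}\,dt\Big)^{1/m}.\]
It remains to show that $\int_0^1|\gamma v|^{-2}dt\ls1$ for a unit vector $v=(v',v'')\in\mathbb C^2$. We have
\[|\gamma v|^2=R^{-2}|v'|^2+R^2|v''-tv'|^2.\]
If $|v'|\le\frac13$, this is at least $\frac14$. If not, it is at least $\frac19(R^{-2}+R^2(t-t_0)^2)$ with $t_0=\operatorname{Re}(v''/v')$, and the integral is at most $9\pi$.
\end{proof}

\begin{lemma}\label{marg}
For every lattice $\Lambda\subset\R^{2d}$, $s\ge1$ and $\eps>0$,
\[\int_{-2}^2\alpha(D_{s,t}\Lambda)^\beta\,dt\ls s^\eps\alpha(\Lambda)^\beta.\]
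\end{lemma}
\begin{proof}
Fix $R\ge2$. Let $K=K(R)\ge1$ bound the norms of $D_{R,t}^{\pm1}$, $0\le t\le1$, on all exterior powers, and put $\eta=\frac12K^{-2}$. For a primitive subgroup $L$ of rank $i$ define
\[\phi(L)=\frac{\eta^{i(2d-i)}}{\cov L},\qquad F(\Lambda)=\max_L\phi(L).\]
Then $\eta^{d^2}\alpha\le F\le\alpha$. Call $L\subset\Lambda$ dominant if $\phi(L)\ge K^{-2}F(\Lambda)$.

There is at most one dominant subgroup of each rank. Indeed, if $L\ne L'$ have rank $i$, then $L\cap L'$ and $L\vee L'$ have ranks $i-j$ and $i+j$ for some $j\ge1$. So \eqref{sub} gives
\[\phi(L)\phi(L')\le\eta^{2j^2}\phi(L\cap L')\phi(L\vee L')<K^{-4}F(\Lambda)^2.\]
Moreover, if $0\le t\le1$ and $F(D_{R,t}\Lambda)=\phi(D_{R,t}L)$, then $L$ is dominant, because
\[\phi(L)\ge K^{-1}F(D_{R,t}\Lambda)\ge K^{-2}F(\Lambda).\]
Apply Lemma \ref{contr} to the wedge product of a basis of each of the at most $2d+1$ dominant subgroups. We obtain, for every lattice $\Lambda$,
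\begin{equation}\label{step}
\int_0^1F(D_{R,t}\Lambda)^\beta\,dt\le C_3F(\Lambda)^\beta,
\end{equation}
where $C_3$ does not depend on $R$. Now choose $R$ so that $C_3\le R^\eps$.

By \eqref{law}, $D_{R,t_n}\cdots D_{R,t_1}=D_{R^n,t}$ with $t=\sum_lR^{-2(l-1)}t_l$. For fixed $t_2,\dots,t_n\in[0,1]$, the number $t$ covers $[\frac13,1]$ as $t_1$ runs over $[0,1]$. Iterating \eqref{step} therefore gives
\[\int_{1/3}^1\alpha(D_{R^n,t}\Lambda)^\beta\,dt\ls R^{n\eps}\alpha(\Lambda)^\beta.\]
Finally, if $R^n\le s<R^{n+1}$ and $|b|\le3$, then $D_{s,t+b}=D_{s/R^n,0}D_{R^n,t}D_{1,b}$. The two outer maps change $\alpha$ by bounded factors, and finitely many translates of $[\frac13,1]$ cover $[-2,2]$.
\end{proof}

Let $1\le s\le s'$. By \eqref{law},
\[D_{s',t}=D_{s'/s,\,b}D_{s,t_0}=D_{s'/s,0}D_{1,b}D_{s,t_0},\qquad b=s^2(t-t_0).\]
The map $D_{s'/s,0}$ shrinks covolumes by a factor of at most $(s'/s)^m$. Hence
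\begin{equation}\label{mono}
G(s',t)\ls G(s,t_0)\qquad\text{if }|t-t_0|\le2s^{-2}.
\end{equation}
Since $m\beta=2$, Lemma \ref{marg} for the lattice $D_{s,t_0}\Z^{2d}$ reads
\begin{equation}\label{loc}
\int_{|t-t_0|\le2s^{-2}}G(s',t)^\beta\,dt\ls(s'/s)^\eps(s')^{-2}G(s,t_0)^\beta.
\end{equation}
As $G(1,0)=1$, we get in particular, for all $s\ge1$,
\begin{equation}\label{glob}
\sup_{|t|\le2}G(s,t)\ls1,\qquad\int_{-2}^2G(s,t)^\beta\,dt\ls s^{\eps-2}.
\end{equation}

\subsection{Large values}
To remove the factor $\la^\eps$, we show that the points where $G(\la,\cdot)$ is large form small, well separated clusters. Compare \cite{BG}.
\begin{lemma}\label{gap}
If $t,t'\in[0,2]$ and $\tau=|t-t'|>0$, then
\[G(\la,t)G(\la,t')\ls\Big(\tau+\frac1{\la^2\tau}\Big)^m.\]
\end{lemma}
\begin{proof}
Let $X_t=\{(h,g)\in\Z^{2d}:|D_{\la,t}(h,g)|\le1\}$. By \eqref{gn}, $\#X_t\approx\la^mG(\la,t)$. By \eqref{box}, the map $((h,g),(h',g'))\mapsto h-h'$ takes $O(\la^m)$ values on $X_t\times X_{t'}$. Take a largest fiber and subtract one of its elements from all of them. This produces $\gs\la^mG(\la,t)G(\la,t')$ distinct integer triples $(h,g,g')$ with
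\[|D_{\la,t}(h,g)|\le2,\qquad|D_{\la,t'}(h,g')|\le2.\]
For such a triple, the vector $b=g-g'$ satisfies
\[|Pb-(t-t')Ph|\le4/\la,\qquad|P^\perp b|\le4.\]
Also $|Ph|\le2\la$ and $|P^\perp h|\le2$. By \eqref{box}, there are $O((1+\la\tau)^m)$ choices of $b$. Given $b$, there are $O((1+(\la\tau)^{-1})^m)$ choices of $h$. Given $h$, there are $O(1)$ choices of $g$ and $g'$. So the number of triples is $O((\la\tau+(\la\tau)^{-1})^m)$.
\end{proof}

\begin{lemma}\label{level}
For $Q\ge1$ and $\eps>0$, the set $E_Q=\{t\in[0,2]:G(\la,t)\ge Q^{-m}\}$ has measure $O(Q^{2+2\eps}\la^{-2})$.
\end{lemma}
\begin{proof}
Since $|E_Q|\le Q^2\int_{E_Q}G(\la,t)^\beta dt$, it is enough to prove
\begin{equation}\label{goal}
\int_{E_Q}G(\la,t)^\beta\,dt\ls Q^{2\eps}\la^{-2}.
\end{equation}
Put $s=C_4Q$, where $C_4$ is a large constant. By Lemma \ref{gap}, any $t,t'\in E_Q$ satisfy
\[|t-t'|>s^{-2}\qquad\text{or}\qquad|t-t'|\le s^2\la^{-2}.\]
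If $s^2>\la$, then \eqref{goal} follows from \eqref{glob}. So assume $s^2\le\la$, and put $s_1=\la/s\ge s$.

Divide $[0,2]$ into intervals $I$ with $\frac12s^{-2}\le|I|\le s^{-2}$. If $I$ contains a point $t_I$ of $E_Q$, then all of $E_Q\cap I$ lies within $s_1^{-2}$ of $t_I$. By \eqref{mono}, $G(s_1,t_I)\ls G(s,t)$ for every $t\in I$. Hence \eqref{loc}, applied at the scales $s_1\le\la$, gives
\[\int_{E_Q\cap I}G(\la,t)^\beta\,dt\ls s^\eps\la^{-2}G(s_1,t_I)^\beta\ls s^{2+\eps}\la^{-2}\int_IG(s,t)^\beta\,dt.\]
Summing over $I$ and using \eqref{glob} at scale $s$ proves \eqref{goal}.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}
~\\
\noindent\textbf{Proof of \eqref{A4}.} When $m=4$ we have $\beta=\frac12$. Lemma \ref{theta} and \eqref{glob} give $A_{k,d,\la}\ls\la^4\cdot\la^{\eps-2}$.

\medskip\noindent\textbf{Proof of \eqref{A5}.} Let $m\ge5$. Since $G(\la,t)\ls1$ on $[0,2]$, Lemma \ref{level} with $\eps=\frac18$ gives
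\[\int_0^2G(\la,t)^{\frac12}\,dt\ls\sum_{Q=1,2,4,\dots}Q^{-\frac m2}|E_Q|\ls\la^{-2}\sum_{Q=1,2,4,\dots}Q^{\frac94-\frac m2}\ls\la^{-2}.\]
Now apply Lemma \ref{theta}. In both cases the restriction bound follows from \eqref{red}.

\medskip\noindent\textbf{Proof of \eqref{low}.} This is the pigeonhole argument of \cite[Section 2]{ZZ}. Here $d\ge5$, so $\#\E\gs\la^{d-2}$ for every $\la$; see \cite{Gro}. Write $\Sigma=\{x_0+u:u\in V^\perp,\ |u|\le1\}$. The set $P^\perp\E$ is covered by $O(\la^k)$ unit balls. So some $S\subset\E$ with $\#S\gs\la^{m-2}$ projects into one unit ball. The function $e_\la(x)=\sum_{n\in S}e^{in\cdot(x-x_0)}$ has $\|e_\la\|^2_{L^2(\T^d)}\approx\#S$, while $|e_\la|\ge(\cos1)\#S$ on $\Sigma$.\qed

\subsection{Proof of Corollary \ref{cor}}
Let $\Sigma$ lie in an affine plane $U$ of codimension $m'\ge4$. In this proof the constants may depend on $\Sigma$. Choose a Schwartz function $\psi$ on $U$ with compact Fourier support and $|\psi|\ge1$ on $\Sigma$, and put $u=\psi\,e_\la|_U$. Summing Theorem \ref{t2} over unit balls of $U$ gives
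\[\|u\|_{L^2(U)}^2\ls\la^{m'-2+\eps}\|e_\la\|^2_{L^2(\T^d)}.\]
The frequencies of $u$ are $O(\la)$. Hence $u=u*\chi_\la$, where $\chi_\la=\la^{d-m'}\chi(\la\,\cdot)$ for a fixed Schwartz function $\chi$, and so $|u|^2\ls|u|^2*|\chi_\la|$. Since $\int_\Sigma|\chi_\la(x-y)|\,d\sigma(x)\ls\la^{m-m'}$ uniformly in $y$, we get $\|e_\la\|^2_{L^2(\Sigma)}\ls\la^{m-m'}\|u\|^2_{L^2(U)}$, as required.\qed

\section{Explicit estimates in codimensions 2 and 3}\label{s4}
In this section we prove Theorem \ref{t3}. By \eqref{red}, only \eqref{A2} and \eqref{A3} need proof. The covering of a shell by thin pieces and the passage to differences both appear in \cite[Section 3]{ZZ}. We combine them with Lemma \ref{tube} and with a gain from the sparseness of the lattice orthogonal to a typical difference.

\begin{lemma}\label{plane}
Let $W\subset\R^d$ be a two-dimensional subspace with orthogonal projection $P_W$, and let $\frac12\le\rho\le\la^{1/2}$. Let $\Gamma\subset\Z^d$ be a subgroup such that
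\begin{equation}\label{sparse}
\text{no nonzero }v\in\Gamma\text{ satisfies }|P_Wv|\le\rho\text{ and }|P_W^\perp v|\le\tfrac12.
\end{equation}
If $S\subset\E$ lies in one coset of $\Gamma$ and $P_W^\perp S$ has diameter at most $10$, then
\[\#S\ls(\la/\rho)^{\frac12}\LL(\la)^{d-1}.\]
\end{lemma}
\begin{proof}
Let $R\le\la$ be the length of some element of $P_WS$. As $|P_W^\perp x|^2$ varies by $O(\la)$ on $S$, we have $|P_Wx|^2=R^2+O(\la)$ for all $x\in S$.

We claim that $P_WS$ is covered by $O((\la/\rho)^{1/2})$ strips of width $\rho$ in $W$. If $R\le\la^{1/2}$, it lies in a disc of radius $O(\la^{1/2})$, and $O(\la^{1/2}/\rho)$ strips suffice. Otherwise put $\delta=\max(\rho,\la/R)\le R$, so that $|P_Wx|=R+O(\delta)$ on $S$. Cut $W$ into $O((R/\delta)^{1/2})$ sectors of angle at most $(\delta/R)^{1/2}$. The part of $P_WS$ in one sector lies in a strip of width $O(\delta)$, hence in $O(\delta/\rho)$ strips of width $\rho$. The total is $O((R\delta)^{1/2}/\rho)$. Since $R\delta\le2\la\rho$, the claim follows.

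Fix one of these strips, with direction $\omega\in W$, and a point $x_0\in S$ projecting into it. Let $T=\rho^{-1}P_W+P_W^\perp$. By \eqref{sparse}, the nonzero vectors of $T\Gamma$ have length at least $\frac12$. If $x\in S$ projects into the strip, then $T(x-x_0)\in T\Gamma$ has length $O(\la)$ and lies within $O(1)$ of $\R\omega$. It is also a zero of
\[f(v)=\rho^{-2}\big(|x_0+T^{-1}v|^2-\la^2\big),\qquad f_2(v)=|P_Wv|^2+\rho^{-2}|P_W^\perp v|^2.\]
Here $f_2(\omega)=1$ and $0\le f_2(v)\le4|v|^2$. By Lemma \ref{tube}, there are $O(\LL(\la)^{d-1})$ such $x$.
\end{proof}

\noindent\textbf{Proof of \eqref{A2}.} Apply Lemma \ref{plane} with $W=V$, $\Gamma=\Z^d$ and $\rho=\frac12$.\qed

\medskip
For the rest of the paper $m=3$. Put
\[B_r=\{v\in\Z^d:|Pv|\le r,\ |P^\perp v|\le2\},\]
so that $\#B_r\ls r^3$ for $r\ge1$.
\begin{lemma}\label{orth}
For $1\le r\le\ell$ and $\eps>0$,
\[\#\{(v,h)\in B_r\times B_\ell:\ v\cdot h=0,\ |Pv|\ge r/2\}\ls r^{2+\eps}\ell^2.\]
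\end{lemma}
\begin{proof}
Fix $v\in B_r$ with $|Pv|\ge r/2$, and let $q_s$ be as in the proof of Lemma \ref{theta}. By Poisson summation, the number of $h\in B_\ell$ orthogonal to $v$ is
\begin{align*}
&\ls\int_0^1\sum_{h\in\Z^d}e^{-\pi q_\ell(h)}\mathrm e(th\cdot v)\,dt=\ell^3\sum_{g\in\Z^d}\int_0^1e^{-\pi q_{1/\ell}(g-tv)}\,dt\\
&\ls\ell^3\sum_{g\in\Z^d}e^{-|P^\perp g|^2}\int_0^1e^{-\pi\ell^2|P(g-tv)|^2}\,dt.
\end{align*}
Let $\delta$ be the minimum of $|P(g-tv)|$ on $[0,1]$, attained at $t_0$. For $t\in[0,1]$ we have
\[\delta^2+\tfrac14r^2(t-t_0)^2\le|P(g-tv)|^2\le2\delta^2+2r^2(t-t_0)^2.\]
Using the first inequality, then $\ell\ge r$, and then the second inequality for $|t-t_0|\le r^{-2}$, we find
\[\int_0^1e^{-\pi\ell^2|P(g-tv)|^2}\,dt\ls\frac{e^{-2r^2\delta^2}}{\ell r}\ls\frac r\ell\int_0^1e^{-r^2|P(g-tv)|^2}\,dt.\]
Now sum over $v$, noting that $q_r(v)\le5$. By \eqref{gn}, the number of pairs is
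\[\ls\ell^2r\int_0^1\sum_{v,g\in\Z^d}e^{-|D_{r,t}(v,g)|^2}\,dt\ls\ell^2r^4\int_0^1G(r,t)\,dt.\]
By \eqref{glob}, $G\ls G^{2/3}$ and the last integral is $O(r^{\eps-2})$.
\end{proof}

\noindent\textbf{Proof of \eqref{A3}.} Let $a\in V^\perp$, $S=\{x\in\E:|P^\perp x-a|\le1\}$ and $N=\#S$. Put $\ell=\la^{6/19}\ge4$.

For some $0\le R\le\la$ we have $|Px|^2=R^2+O(\la)$ on $S$. Every $y\in V$ within distance $\ell$ of $PS$ then satisfies $|y|^2=R^2+O(\la\ell)$, and such $y$ fill a volume $O(\la^2\ell)$. Thus $PS$ meets $O(\la^2/\ell^2)$ cubes of a grid of cubes of diameter $\ell$ in $V$. By Cauchy--Schwarz,
\begin{equation}\label{cs}
N^2\ell^2\la^{-2}\ls\sum_{h\in B_\ell}\#S_h,\qquad S_h=\{x\in S:x+h\in S\}.
\end{equation}
The vectors $h\in B_1$ contribute $O(N)$.

Let $h\in B_\ell\setminus B_1$. Every $x\in S_h$ satisfies $2h\cdot x=-|h|^2$, so $S_h$ lies in a coset of $\Gamma_h=\Z^d\cap h^\perp$. For $x,x'\in S_h$ we also have
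\[|Ph\cdot P(x-x')|=|P^\perp h\cdot P^\perp(x-x')|\le4.\]
Let $W=V\cap(Ph)^\perp$. Since $|Ph|>1$, the set $P_W^\perp S_h$ has diameter at most $6$. Let $\rho(h)$ be the largest $\rho\in\{\frac12,1,2,4,\dots\}$ with $\rho\le\ell^{1/2}$ for which $\Gamma_h$ and $W$ satisfy \eqref{sparse}. The value $\frac12$ always qualifies. Lemma \ref{plane} gives
\begin{equation}\label{Sh}
\#S_h\ls\la^{\frac12+\eps}\rho(h)^{-\frac12}.
\end{equation}

We claim that
\begin{equation}\label{few}
\#\{h\in B_\ell\setminus B_1:\rho(h)=\rho\}\ls\rho^2\ell^{2+\eps}.
\end{equation}
If $2\rho>\ell^{1/2}$, this follows from $\#B_\ell\ls\ell^3$. Otherwise \eqref{sparse} fails for $2\rho$. So there is a nonzero integer vector $v$ with $v\cdot h=0$, $|P^\perp v|\le\frac12$ and $|Pv|\le2\rho+\frac12\le4\rho$. Since $|v|\ge1$, we have $|Pv|>\frac12$. Summing Lemma \ref{orth} over the dyadic $r$ with $1\le r\le4\rho\le\ell$ proves \eqref{few}.

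Insert \eqref{Sh} and \eqref{few} into \eqref{cs} and sum over dyadic $\rho\le\ell^{1/2}$. This yields
\[N^2\ell^2\la^{-2}\ls N+\la^{\frac12+2\eps}\ell^{\frac{11}4}.\]
Therefore
\[N\ls\la^2\ell^{-2}+\la^{\frac54+\eps}\ell^{\frac38}\ls\la^{\frac{26}{19}+\eps}.\]
This proves \eqref{A3} and completes the proof of Theorem \ref{t3}.\qed

\end{document}
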